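\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\hZ{\widehat{\Z}}
\newcommand\hpi{\widehat{\pi}}
\newcommand\hL{\widehat{\Lambda}}
\newcommand\tM{\widetilde{M}}
\newcommand\tW{\widetilde{W}}
\newcommand\sign{\operatorname{sign}}
\newcommand\tr{\operatorname{tr}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\co{\colon\thinspace}
\renewcommand\theenumi{\roman{enumi}}

\begin{document}

\title[Admissible surgery in finite covers]{Admissible surgery in finite covers and the classification of $3$--manifolds}
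\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Surgery along $\pm1$--framed, algebraically split, null-homologous links generates a coarse equivalence relation on $3$--manifolds, the degree zero part of the Cochran--Melvin theory of finite type invariants. We prove that two closed oriented $3$--manifolds which are related in this way in arbitrarily deep finite covers are diffeomorphic. For the proof we show that the signature defects of finite covers, or equivalently the $\rho$--invariants of representations with finite image, form a complete invariant of closed oriented $3$--manifolds. This extends the Atiyah--Bott theorem on lens spaces to all closed oriented $3$--manifolds. For hyperbolic pieces we use the recent profinite rigidity theorem for lattices in $\mathrm{PSL}_2(\C)$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Admissible surgery}

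Unless stated otherwise, $3$--manifolds in this paper are closed, connected and oriented. We write $M\cong M'$ if there is an orientation-preserving diffeomorphism from $M$ to $M'$.

A framed link $L$ in $M$ is \emph{admissible} if its components are null-homologous, their linking numbers vanish, and their framings are $\pm1$. Cochran, Gerges and Orr \cite{CGO} showed that two $3$--manifolds are related by surgery on such a link exactly when their first homology groups, linking forms and triple cup products match. Cochran and Melvin \cite{CM} built a theory of finite type invariants on admissible links. They proposed to classify $3$--manifolds in two steps: first find the admissible surgery class, which is what the invariants of degree zero see, and then try to separate the manifolds in one class by invariants of higher degree.

Habiro and Widmer \cite{HW} gave a Kirby calculus for admissible links when $H_1M$ is free abelian. Their method is to work over a quotient $G=\pi_1M/N$ with \emph{$N$--links}, that is, framed links whose components represent elements of $N$. Surgery along an $N$--link $L$ carries the projection $\varphi\co\pi_1M\to G$ to an epimorphism $\varphi_L\co\pi_1M_L\to G$.

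In this paper we combine the two notions and let $G$ run through the finite quotients. It turns out that the first step of the Cochran--Melvin program then solves the whole classification problem.

\subsection{Admissible surgery in finite covers}

Let $\varphi\co\pi_1M\to G$ be an epimorphism onto a finite group, with kernel $N$. We call an $N$--link \emph{$N$--admissible} if its preimage in the cover of $M$ corresponding to $N$ is admissible. Surgeries $(M,\varphi)\mapsto(M_L,\varphi_L)$ along such links, together with orientation-preserving diffeomorphisms over $K(G,1)$, generate \emph{surgery equivalence over $G$}. For $G=1$ this is the relation studied in \cite{CGO}.

We say that $M$ and $M'$ are \emph{virtually surgery equivalent} if, for any finite index subgroups $H\subset\pi_1M$ and $H'\subset\pi_1M'$, there are a finite group $G$ and epimorphisms
\[
\varphi\co\pi_1M\to G,\qquad \varphi'\co\pi_1M'\to G
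\]
with $\ker\varphi\subset H$ and $\ker\varphi'\subset H'$ such that $(M,\varphi)$ and $(M',\varphi')$ are surgery equivalent over $G$. Here is our first main result.

\begin{theorem}\label{main1}
For closed, connected, oriented $3$--manifolds $M$ and $M'$, the following conditions are equivalent.
\begin{enumerate}
\item $M\cong M'$.
\item $M$ and $M'$ are virtually surgery equivalent.
\end{enumerate}
\end{theorem}

Admissibility cannot be omitted. The lens spaces $L(7,1)$ and $L(7,2)$ are oriented homotopy equivalent, hence bordant over $K(\Z/7,1)$, and so they are related by surgery on a null-homotopic link. The condition on $H'$ cannot be omitted either, since a connected sum with an integral homology sphere is an $N$--admissible surgery for every $N$.

\subsection{Signature defects of finite covers}\label{intro-rho}

Let $G$ be finite and let $\varphi\co\pi_1M\to G$ be any homomorphism. For some $r>0$, the union of $r$ copies of $M$ bounds a compact oriented $4$--manifold $W$ over $K(G,1)$. For a unitary representation $\alpha$ of $G$, set
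\begin{equation}\label{rho}
\rho_\alpha(M,\varphi)=\frac1r\bigl(\dim\alpha\cdot\sign W-\sign_\alpha W\bigr)\in\Q,
\end{equation}
where $\sign_\alpha$ is the signature with coefficients twisted by $\alpha$. Up to a sign convention, this is the $\rho$--invariant of Atiyah, Patodi and Singer \cite{APS}; for cyclic $G$ it is the invariant of Casson and Gordon \cite{CG}. Let $\rho(M,\varphi)$ be the function $\alpha\mapsto\rho_\alpha(M,\varphi)$, and form the finite multiset
\[
R_G(M)=\{\rho(M,\varphi)\mid\varphi\in\Hom(\pi_1M,G)\}.
\]
Our second main result is that these lists of rational numbers are a complete invariant.

\begin{theorem}\label{main2}
For closed, connected, oriented $3$--manifolds $M$ and $M'$, the following conditions are equivalent.
\begin{enumerate}
\item $M\cong M'$.
\item $R_G(M)=R_G(M')$ for every finite group $G$.
\end{enumerate}
\end{theorem}

The function $\rho(M,\varphi)$ is unchanged by $N$--admissible surgery. So Theorem \ref{main2} says that finite type invariants of finite covers separate $3$--manifolds, and do so in degree zero. We make no claim about the ordinary finite type invariants, for which $G=1$.

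The same proof gives the following.

\begin{corollary}\label{main3}
Suppose that, for any finite index subgroups $H\subset\pi_1M$ and $H'\subset\pi_1M'$, there are epimorphisms $\varphi,\varphi'$ onto a finite group $G$ with kernels in $H,H'$, and an oriented topological cobordism $W$ over $K(G,1)$ from $(M,\varphi)$ to $(M',\varphi')$ with $H_*(W,M;\Q[G])=0$. Then $M\cong M'$.
\end{corollary}

This contains the known fact that $h$--cobordant oriented $3$--manifolds are diffeomorphic; see Kwasik and Schultz \cite{KS}.

\subsection{Profinite rigidity}

For lens spaces, Theorem \ref{main2} is due to Atiyah and Bott \cite{AB}. In general, $R_G(M)$ has $|\Hom(\pi_1M,G)|$ elements, so these multisets determine the profinite completion of $\pi_1M$. We rely on much of what is known about this completion. Wilton and Zalesskii \cite{WZ17,WZ19} proved that it detects the geometry, the prime decomposition and the JSJ decomposition. Following Liu's finiteness theorem \cite{Liu}, recent preprints of Xu \cite{Xu26} and Hou \cite{Hou} show that it determines a hyperbolic $3$--manifold of finite volume. Their result is stated as Theorem \ref{xu} below and is used only when there is a hyperbolic piece.

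The completion does not classify $3$--manifolds. It fails for lens spaces, and it does not see the orientations of the prime summands. It also fails for three infinite families of aspherical manifolds: the torus bundles of Funar \cite{Funar}, the Seifert manifolds of Hempel \cite{Hempel}, and the graph manifolds of Wilkes \cite{Wil18}. Funar's pairs even have the same Turaev--Viro invariants for all spherical fusion categories.

We treat these three families by one method. A profinite isomorphism may multiply the class of a Seifert fiber by a unit $\lambda\in\hZ^\times$. We find a deck transformation which extends over a $4$--manifold and rotates by $2\pi/n$ at its fixed points. By the $G$--signature theorem, its signature defect contains the factor $\cot(\pi/n)$, which grows linearly in $n$. For the other manifold the factor is $\cot(\pi\lambda/n)$, and this can grow at the same rate only if $\lambda=\pm1$. For torus bundles, a similar comparison shows that a profinite solution of a quadratic equation comes from an integral one.

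\subsection{Organization of the paper}

Section \ref{sec-sig} collects the facts about signatures that we need. In Section \ref{sec-iso} we reduce the three results above to one statement about profinite isomorphisms, Theorem \ref{key}, and reduce that statement to aspherical manifolds. In Section \ref{sec-deg} we study the action on the fundamental class and settle the hyperbolic case. Sections \ref{sec-seifert}, \ref{sec-sol} and \ref{sec-jsj} treat Seifert manifolds, Sol manifolds and non-geometric manifolds, respectively.

\section{Signature defects}\label{sec-sig}

\subsection{The Atiyah--Singer invariant}

The number \eqref{rho} does not depend on $W$, because $\sign_\alpha=\dim\alpha\cdot\sign$ for closed $4$--manifolds over $K(G,1)$. This identity holds for topological $4$--manifolds as well, since the reduced bordism groups of $K(G,1)$ are torsion.

The following properties are immediate. The number $\rho_\alpha(M,\varphi)$ depends only on $M$ and the conjugacy class of $\alpha\varphi$. It is additive under connected sum. It vanishes if $\varphi$ is trivial or if $M=S^1\times S^2$. By the first property, $\rho(M,\varphi)$ determines $\rho(M,f\varphi)$ for every homomorphism $f$ from $G$ to a finite group.

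Let $\tM$ and $\tW$ be the principal $G$--bundles over $M$ and $W$. For $g\in G\setminus\{1\}$, the \emph{Atiyah--Singer invariant} \cite[Section 7]{AS} is
\[
\sigma(g,\tM)=-\tfrac1r\sign(g,\tW).
\]
It depends only on the oriented manifold $\tM$ and the diffeomorphism $g$. Decomposing $H_2(\tW;\C)$ into isotypic parts gives
\begin{equation}\label{fourier}
\rho_\alpha(M,\varphi)=\frac1{|G|}\sum_{g\ne1}\sigma(g,\tM)\bigl(\tr\alpha(g)-\dim\alpha\bigr).
\end{equation}
The functions $\tr\alpha-\dim\alpha$ span the class functions vanishing at $1$. Hence $\rho(M,\varphi)$ and $\sigma(-,\tM)$ determine each other.

Suppose that $\tM=\partial X$ for a compact oriented $4$--manifold $X$, and that $g$ extends to a periodic diffeomorphism of $X$ with orientable fixed surfaces. The $G$--signature theorem \cite[Section 6]{AS} gives
\begin{equation}\label{gsig}
\sigma(g,\tM)=-\sum_x\cot\frac{\theta_x}2\cot\frac{\psi_x}2+\sum_F(F\cdot F)\csc^2\frac{\psi_F}2-\sign(g,X).
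\end{equation}
Here $x$ runs over the isolated fixed points, and $\theta_x,\psi_x$ are the rotation angles in an oriented splitting of $T_xX$ into two planes. In the second sum $F$ runs over the fixed surfaces, and $\psi_F$ is the normal rotation angle. Note that $|\sign(g,X)|\le b_2(X)$.

\subsection{Invariance under surgery}

\begin{lemma}\label{invariance}
We have $\rho(M,\varphi)=\rho(M',\varphi')$ if the two pairs are surgery equivalent over $G$, or if they are joined by a cobordism as in Corollary \ref{main3}.
\end{lemma}

\begin{proof}
By additivity of signatures, it is enough to have a cobordism $W$ over $K(G,1)$ with $\sign(g,\tW)=0$ for all $g\neq1$. In the situation of Corollary \ref{main3} the intersection form of $\tW$ is zero.

Let $W$ be the trace of surgery along an $N$--admissible link. Then $\tW$ is the trace of surgery along an admissible link in $\tM$. The subgroup $H_2\tM\subset H_2\tW$ lies in the radical of the intersection form. The quotient has a basis given by the $2$--handles, in which the form is diagonal with entries $\pm1$. The group $G$ permutes this basis freely. Hence the positive and negative parts are multiples of the regular representation, and $\sign(g,\tW)=0$ for $g\ne1$.
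\end{proof}

\section{$\rho$--isomorphisms}\label{sec-iso}

\subsection{Reduction of the main results}

Set $\pi=\pi_1M$ and $\pi'=\pi_1M'$. A hat denotes profinite completion, and homomorphisms of profinite groups are continuous. An isomorphism $\Phi\co\hpi\to\hpi'$ matches the finite covers of $M$ with those of $M'$. We mark corresponding objects by a prime.

We call $\Phi$ a \emph{$\rho$--isomorphism} if
\[
\rho(M,\varphi'\Phi)=\rho(M',\varphi')
\]
for every homomorphism $\varphi'$ from $\hpi'$ to a finite group. It is enough to check this on a cofinal family of finite quotients. By \eqref{fourier}, the condition says that
\begin{equation}\label{match}
\sigma(g,Y)=\sigma(\Phi(g),Y')
\end{equation}
for all corresponding finite regular covers $Y,Y'$ and all deck transformations $g\ne1$ of $Y$. It follows that a $\rho$--isomorphism restricts to a $\rho$--isomorphism for any pair of corresponding finite covers.

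\begin{theorem}\label{key}
If there is a $\rho$--isomorphism $\hpi\to\hpi'$, then $M\cong M'$.
\end{theorem}

The $\rho$--isomorphism need not itself be induced by a diffeomorphism. For example, all $\rho$--invariants of $T^3$ vanish.

\begin{proof}[Proof of Theorems \ref{main1} and \ref{main2} and Corollary \ref{main3}, assuming Theorem \ref{key}]
In both theorems (i) clearly implies (ii). For the other assertions we construct a $\rho$--isomorphism by the compactness argument of \cite{DFPR}.

For a finitely generated group $\Gamma$, let $\Gamma_n$ be its quotient by the intersection of all normal subgroups of index at most $n$. This is a finite group. Let $I_n$ be the set of isomorphisms $\pi_n\to\pi'_n$ which match the $\rho$--invariants of the projections $\pi\to\pi_n$ and $\pi'\to\pi'_n$. The finite sets $I_n$ form an inverse system, and an element of the limit is a $\rho$--isomorphism. So we have to show that each $I_n$ is non-empty.

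Assume Theorem \ref{main1}(ii) or the hypothesis of Corollary \ref{main3}, and take for $H,H'$ the kernels of the two projections. Then $\varphi$ and $\varphi'$ induce isomorphisms $\pi_n\cong G_n\cong\pi'_n$. The composite lies in $I_n$ by Lemma \ref{invariance}.

Now assume Theorem \ref{main2}(ii). Let $E_G(M)\subset R_G(M)$ be the multiset coming from epimorphisms. Then $R_G(M)$ is the union of the images of $E_K(M)$ over all subgroups $K\subset G$. By induction on $|G|$ we get $E_G(M)=E_G(M')$ for all $G$. Hence there is an epimorphism $\pi'\to\pi_n$ with the same $\rho$--invariants as $\pi\to\pi_n$. It factors through $\pi'_n$. By symmetry $|\pi_n|=|\pi'_n|$, so it gives an element of $I_n$.
\end{proof}

The rest of the paper proves Theorem \ref{key}. We fix a $\rho$--isomorphism $\Phi\co\hpi\to\hpi'$.

\subsection{Prime summands}

Write $M$ as the connected sum of irreducible manifolds $M_1,\dots,M_m$, none of them $S^3$, and some copies of $S^1\times S^2$. Do the same for $M'$. By \cite[Theorem A]{WZ19}, the two manifolds have the same number of summands of each kind, and after reindexing $\Phi$ maps $\widehat{\pi_1M_i}$ onto a conjugate of $\widehat{\pi_1M'_i}$. Composing with a conjugation, we get isomorphisms $\Phi_i\co\widehat{\pi_1M_i}\to\widehat{\pi_1M_i'}$.

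Each $\Phi_i$ is a $\rho$--isomorphism. Indeed, extend a given $\psi\co\widehat{\pi_1M'_i}\to G$ to $\varphi'\co\hpi'\to G$ by the trivial map on all other free factors. Then $\varphi'\Phi$ is conjugate to $\psi\Phi_i$ on $\pi_1M_i$, and is trivial on $\pi_1M_j$ for $j\ne i$. By additivity,
\[
\rho(M_i,\psi\Phi_i)=\rho(M,\varphi'\Phi)=\rho(M',\varphi')=\rho(M'_i,\psi).
\]
Thus we may assume that $M$ and $M'$ are irreducible.

\subsection{Finite fundamental groups}

Suppose that $\pi$ is finite, and identify it with $\pi'$ by $\Phi$. By geometrization, $M$ and $M'$ come from two free orthogonal actions of $\pi$ on $S^3$. These have the same function $\sigma$. Atiyah and Bott \cite[proof of Theorem 7.27]{AB} showed that $\sigma$ determines a free orthogonal action of a cyclic group on a sphere up to isomorphism of real representations. Applying this to the cyclic subgroups of $\pi$, we see that our two representations have the same character. So there is an equivariant isometry of $S^3$.

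If this isometry reverses the orientation, then $\sigma=-\sigma$. Formula \eqref{gsig} for $X=D^4$ shows that $\sigma(g,S^3)\ne0$ unless $g=-1$. Hence $M$ is $S^3$ or $\R P^3$, and both have orientation-reversing diffeomorphisms. In either case $M\cong M'$.

From now on $M$ and $M'$ are aspherical. By \cite[Theorem 8.4]{WZ17}, either both are geometric with the same geometry, or both are non-geometric.

\section{The fundamental class}\label{sec-deg}

\subsection{Plumbed covers}\label{plumbed}

We call a non-geometric graph manifold $Y$ \emph{plumbed} if
\begin{itemize}
\item each JSJ piece is a product $F_v\times S^1$,
\item each JSJ torus lies between two different pieces, and the fibers of these pieces form a basis of its first homology.
\end{itemize}
Such a $Y$ bounds a plumbing $W$ of oriented disk bundles over closed oriented surfaces $\Sigma_v$; see \cite{Neumann}. The surfaces have one transverse intersection point, positive or negative, for each JSJ torus. The manifold $W$ deformation retracts to $\bigcup\Sigma_v$, and the complement of $\bigcup\Sigma_v$ is a collar of $Y$. The fiber $h_v$ of $F_v\times S^1$ is a meridian of $\Sigma_v$. The classes $h_v$ generate a direct summand of $H_1Y$, which is presented by the intersection matrix of $W$.

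\begin{lemma}\label{covers}
Let $M$ be a non-geometric graph manifold. Then $M$ has a plumbed finite cover $Y_1$ with two pieces $v,w$ such that the following holds. For every $n$ there is a plumbed $n$--fold cover $Y_n\to Y_1$ in which each piece has connected preimage, the intersection matrix is $n$ times that of $Y_1$, and $\Sigma_v$ and $\Sigma_w$ meet in exactly $n$ points, all of the same sign.
\end{lemma}

\begin{proof}
The construction of $Y_1$ is standard; compare \cite{LW}. First pass to a finite cover in which every piece is $F\times S^1$ with $F$ of positive genus. For a JSJ torus $T$, let $p_T$ be the index in $\pi_1T$ of the subgroup generated by the two fibers. Each $F$ has a finite cover in which every boundary circle over $T$ has degree $p_T$. Its product with $S^1$ induces on $T$ the cover given by that subgroup. So suitable numbers of copies of these products glue up to a finite cover in which adjacent fibers form a basis. Finally, pull back a finite cover of the JSJ graph without loops or multiple edges. This gives $Y_1$. Let $v,w$ be any two adjacent pieces.

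Let $W_1$ be the plumbing bounded by $Y_1$. Choose a homomorphism $\pi_1W_1\to\Z/n$ which is surjective on the fundamental group of every surface of the plumbing. The boundary $Y_n$ of the associated cover of $W_1$ has the required properties.
\end{proof}

\subsection{The degree of $\Phi$}

Fundamental groups of compact $3$--manifolds are good in the sense of Serre \cite{AFW}: with finite coefficients, they have the same cohomology as their completions. Hence $H_3(\hpi;\hZ)\cong\hZ$, with generator $[M]$, and
\[
\Phi_*[M]=\deg\Phi\cdot[M']
\]
for a unit $\deg\Phi\in\hZ^\times$. This unit does not change when we pass to corresponding finite covers.

\begin{proposition}\label{degree}
If $M$ is not modelled on $\mathbb{E}^3$ or $\mathbb{H}^2\times\R$, then $\deg\Phi=1$.
\end{proposition}

\begin{proof}
We first claim that for every $n$ some finite cover of $M$ has an element of order $n$ in its first homology. If $M$ is hyperbolic or has a hyperbolic JSJ piece, then every finite abelian group is a direct summand of the first homology of a finite cover, by Sun \cite{Sun} and Chu and Groves \cite{ChuG}. If $M$ is Seifert fibered with non-zero Euler number, take a circle bundle with Euler number divisible by $n$. If $M$ is a Sol manifold, take a torus bundle whose monodromy is the identity modulo $n$. In the remaining case take $Y_n$ from Lemma \ref{covers}; its intersection matrix is $n$ times a matrix with an entry $\pm1$.

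Now let $Y,Y'$ be corresponding finite covers, and let $n$ be the exponent of the torsion subgroup of $H_1Y\cong H_1Y'$. For $\chi,\xi\in H^1(Y;\Z/n)$, set
\[
\ell_Y(\chi,\xi)=\tfrac1n\langle\chi\cup\beta\xi,[Y]\rangle\in\Q/\Z,
\]
where $\beta$ is the Bockstein. Up to sign, this is the linking form evaluated on the integral Bocksteins of $\chi$ and $\xi$. So it is symmetric and takes a value of order $n$. Regard $\chi$ as a representation into $U(1)$. The signature formula for cyclic branched covers \cite[Section 2]{CG} gives the standard congruence
\[
\rho_\chi(Y)\equiv\pm2\ell_Y(\chi,\chi)\pmod\Z,
\]
with a universal sign. For $\chi,\xi\in H^1(Y';\Z/n)$, we have
\[
\ell_Y(\Phi^*\chi,\Phi^*\xi)=\deg\Phi\cdot\ell_{Y'}(\chi,\xi).
\]
Since $\Phi$ preserves $\rho$, we get $2(\deg\Phi-1)\ell_{Y'}(\chi,\chi)=0$ for all $\chi$. By polarization, $n$ divides $4(\deg\Phi-1)$. By the claim, every positive integer divides $4(\deg\Phi-1)$, and so $\deg\Phi=1$.
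\end{proof}

\subsection{Hyperbolic manifolds}

\begin{theorem}[{Xu \cite{Xu26}, Hou \cite[Theorem 2.9]{Hou}}]\label{xu}
Let $\Gamma,\Gamma'$ be lattices in $\mathrm{PSL}_2(\C)$. Every isomorphism $\widehat\Gamma\to\widehat{\Gamma}'$ is the completion of an isomorphism $\Gamma\to\Gamma'$, followed by an inner automorphism.
\end{theorem}

If $M$ is hyperbolic, then by this theorem and Mostow rigidity, $\Phi$ is induced up to conjugation by a diffeomorphism $M\to M'$. Its degree is $1$ by Proposition \ref{degree}. This proves Theorem \ref{key} in the hyperbolic case.

\section{Seifert manifolds}\label{sec-seifert}

\subsection{Seifert invariants}

Let $S$ be a closed, oriented, aspherical Seifert manifold, and let $h\in\pi_1S$ be a regular fiber. The oriented fibration is classified by the base surface, the Euler number $e\in\Q$, and the invariants $(p_i,b_i)$ of the exceptional fibers, where $b_i\in(\Z/p_i)^\times$ and $e+\sum b_i/p_i\in\Z$; see \cite{Orlik}. Let $B=\pi_1S/\langle h\rangle$ be the orbifold group of the base, with cone subgroups $C_i\cong\Z/p_i$.

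We use two known facts.
\begin{itemize}
\item The $C_i$ represent, without repetition, the conjugacy classes of maximal finite subgroups of $\widehat B$; see \cite[Theorem 5.1]{BCR} and \cite[Section 4]{Wil17}.
\item For Nil manifolds, and for Seifert manifolds with hyperbolic base orbifold, with or without boundary, any isomorphism of profinite completions preserves the closure of the fiber subgroup \cite[Section 5]{Wil17}.
\end{itemize}
The next lemma is an oriented form of a computation of Wilkes \cite{Wil17,Wil18}.

\begin{lemma}\label{kappa}
Let $S,S'$ be as above, and let $\Theta\co\widehat{\pi_1S}\to\widehat{\pi_1S'}$ be an isomorphism with $\Theta(h)=h'^\lambda$ for some $\lambda\in\hZ^\times$. Then the base surfaces are homeomorphic, and $\Theta$ induces a bijection of exceptional fibers such that
\[
p_i'=p_i,\qquad b_i'\equiv\kappa b_i\pmod{p_i},\qquad e'=\kappa e\ \text{ in }\hZ\otimes\Q,
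\]
where $\kappa=\lambda^2/\deg\Theta$.
\end{lemma}

\begin{proof}
The induced isomorphism $\Psi\co\widehat B\to\widehat{B}'$ matches the cone subgroups up to conjugacy. It also matches the orientation characters $w$ and $w'$, since these describe the action on the fiber. Let $F,F'$ be corresponding orientable surfaces covering the two orbifolds, of degree $d$. They have the same genus, so the orbifolds have the same Euler characteristic. Hence the base surfaces are homeomorphic.

Orient $F$ using $h$ and the orientation of $S$, and similarly $F'$. Write $\Psi_*[F]=\mu[F']$. The third homology of the circle bundle over $F$ is naturally $H_2F\otimes\langle h\rangle$, so $\deg\Theta=\lambda\mu$ and $\kappa=\lambda/\mu$.

The Seifert invariants identify $H^2(B;\Z^w)$ with the group
\[
\Bigl\{(e,(b_i))\in\Q\oplus\bigoplus_i\Z/p_i\ \Big|\ e+\sum_ib_i/p_i\in\Z\Bigr\}.
\]
Here $e$ is $1/d$ times the value on $[F]$, and $b_i$ is the restriction to $C_i$. The group $B$ is good, so $H^2(\widehat B;\hZ^w)$ is obtained by tensoring with $\hZ$. The map $\Psi^*$ multiplies the coordinate $e$ by $\mu$, and the coordinate $b_i$ by some unit $\mu_i$. Apply it to the class with $e=-1/p_i$, $b_i=1$ and all other coordinates zero. The image satisfies the integrality condition, so $\mu_i\equiv\mu\pmod{p_i}$.

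Finally, the extension classes $x,x'$ of $\pi_1S,\pi_1S'$ satisfy $\Psi^*x'=\lambda x$. Hence $\mu e'=\lambda e$ and $\mu b_i'\equiv\lambda b_i$.
\end{proof}

\subsection{Non-zero Euler number}

Suppose that $M$ is modelled on Nil or $\widetilde{\mathrm{SL}}_2$. Lemma \ref{kappa} applies to $\Phi$, and $\kappa=\lambda^2$ by Proposition \ref{degree}. Since $e\ne0$, the unit $\kappa=e'/e$ is rational, hence equal to $\pm1$. As $-1$ is not a square modulo $3$, we have $\kappa=1$. So the Seifert invariants agree and $M\cong M'$.

\subsection{Zero Euler number}

The six orientable flat manifolds are distinguished, up to orientation, by their first homology. The three with holonomy $1$, $\Z/2$ or $(\Z/2)^2$ have orientation-reversing diffeomorphisms, so for them there is nothing more to prove. For the other three, the closure of the fiber subgroup is the center of $\hpi$.

Thus, in the remaining flat cases and for the geometry $\mathbb H^2\times\R$, we have $\Phi(h)=h'^\lambda$ with $\lambda\in\hZ^\times$. By Lemma \ref{kappa} it suffices to show that $M$ and $M'$ have the same list of invariants $(p_i,b_i)$. Passing to the orientation cover of the base doubles this list, so we may assume that the base is orientable.

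Fix an exceptional fiber of multiplicity $p$. We may assume $p\ge3$. Let $c\in\pi$ be its class, with $c^p=h$. The image $a\in B$ of $c$ is a rotation of order $p$, and its angle $\theta$ determines $b$. Define $c',\theta'$ in the same way for the corresponding fiber of $M'$. The preimage in $\hpi'$ of a cone subgroup is the procyclic group generated by the exceptional fiber, so $\Phi(c)$ is conjugate to $c'^\lambda$. We have to prove $\theta=\theta'$.

Since $e=0$, there is a homomorphism $\tau\co\pi\to\Z$ with $l=\tau(h)>0$. Choose a finite quotient $Q$ of $\widehat B\cong\widehat{B}'$ through which $\tau\bmod l$ factors, and in which non-conjugate elements of finite order of $B$ remain non-conjugate, and likewise for $B'$. This is possible because Fuchsian groups \cite{FR} and finitely generated virtually abelian groups are conjugacy separable. The kernel of $B\to Q$ is the group of a closed surface $F$.

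For $n\ge1$, let $G$ be the image of $\pi\to Q\times\Z/nl$, and let $Y$ be the associated cover. It is a circle bundle over $F$, with fiber $h^n$ and Euler number zero. The group $G$ acts by bundle maps, so it acts on the associated disk bundle $X$. The intersection form of $X$ is zero.

Let $g\in G$ and $\bar a\in Q$ be the images of $c$. A point of $F$ is fixed by $\bar a$ exactly when some rotation in $B$ about a lift of that point maps to $\bar a$. By the choice of $Q$, such a rotation is conjugate to $a$. Hence the number of fixed points is $k=|Z_Q(\bar a)|/p$, where $Z_Q$ denotes the centralizer. Moreover, a conjugate of $g$ which has image $\bar a$ equals $g$, because $\Z/nl$ is abelian. So near the fiber over each fixed point, $g$ acts as a conjugate of $c$. It follows that $g$ has $k$ fixed points in $X$, each with angles $\theta$ and $2\pi/pn$.

The same argument applies to $c'^\lambda$ in $M'$, with the same groups $G$ and $Q$. It gives $k$ fixed points with angles $\lambda\theta'$ and $2\pi\lambda/pn$. By \eqref{gsig} and \eqref{match},
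\begin{equation}\label{cot}
\cot\frac\theta2\,\cot\frac\pi{pn}=\cot\frac{\lambda\theta'}2\,\cot\frac{\pi\lambda}{pn}\qquad\text{for all }n\ge1.
\end{equation}
As $p\ge3$, the absolute value of the left side grows linearly in $n$. So $\lambda$ is congruent modulo $pn$ to an integer bounded independently of $n$. Taking factorials for $n$, we see that $\lambda$ is an integer, and hence $\lambda=\pm1$. Now \eqref{cot} gives $\theta=\theta'$. This proves Theorem \ref{key} for Seifert manifolds.

\section{Sol manifolds}\label{sec-sol}

\subsection{Two lemmas}

Let $K$ be the orientable twisted $I$--bundle over the Klein bottle. Conjugation in $\pi_1K$ defines an involution of the index two subgroup $\pi_1\partial K$.

\begin{lemma}\label{klein}
Let $K,K'$ be two such bundles. An isomorphism $\pi_1\partial K\to\pi_1\partial K'$ which commutes with the involutions is induced by a diffeomorphism $K\to K'$.
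\end{lemma}

\begin{proof}
Write $\pi_1K=\langle x,y\mid xyx^{-1}=y^{-1}\rangle$. The boundary group has the basis $x^2,y$ of eigenvectors, with eigenvalues $1,-1$. So the isomorphism is $x^2\mapsto x'^{\pm2}$, $y\mapsto y'^{\pm1}$. All four maps come from diffeomorphisms of the Klein bottle.
\end{proof}

\begin{lemma}\label{powers}
Let $A\in\mathrm{SL}_2(\Z)$ have trace greater than $2$, and let $\nu\in\hZ$. If $A^\nu=I$, then $\nu=0$. If $\tr A^\nu=\tr A$, then $\nu=\pm1$.
\end{lemma}

\begin{proof}
Let $\epsilon>1$ be an eigenvalue of $A$, and consider the integers
\begin{equation}\label{lucas}
n_m=\frac{\epsilon^m-\epsilon^{-m}}{\epsilon-\epsilon^{-1}}.
\end{equation}
By Carmichael's theorem \cite{Car}, for all large $m$ there is a prime $p$ dividing $n_m$ and none of $n_1,\dots,n_{m-1}$. For large $m$ this prime does not divide $(\tr A)^2-4$. Then $\epsilon^2$ has order $m$ modulo a prime of $\Q(\epsilon)$ above $p$. The first hypothesis now gives $\nu\equiv0\pmod m$. The second gives $\epsilon^\nu\equiv\epsilon^{\pm1}$, and so $\nu\equiv\pm1\pmod m$. As $m$ is any large integer, the lemma follows.
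\end{proof}

\subsection{The fiber lattice}

Let $M$ be a Sol manifold. It is either a torus bundle or a union of two copies of $K$. The torus gives a normal subgroup $\Lambda\cong\Z^2$ of $\pi$, and $D=\pi/\Lambda$ is infinite cyclic or infinite dihedral. Let $t_0$ generate the group of translations in $D$, and let $A_0$ be its action on $\Lambda$. The preimage $\pi_0$ of $\langle t_0^2\rangle$ is the group $\Lambda\rtimes\langle t\rangle$ of a torus bundle with monodromy $A=A_0^2$, and $\tr A>2$.

By Lemma \ref{powers}, $\widehat D$ acts faithfully on $\hL$. For every open subgroup $U\subset\hpi_0$, the closed commutator subgroup of $U$ is open in $\hL$, so its centralizer in $\hpi$ is $\hL$. Therefore $\Phi$ restricts to an isomorphism
\[
f\co\hL\to\hL'
\]
and induces an isomorphism $\widehat D\to\widehat D'$. The latter sends $t_0$ to $t_0'^{\,\nu}$ for some $\nu\in\hZ^\times$. In particular, $\pi_0$ corresponds to $\pi_0'$ and $fAf^{-1}=A'^\nu$.

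The torsion subgroup of $H_1\pi_0$ has order $\tr A-2$. Hence $\tr A'=\tr A=\tr A'^\nu$, and $\nu=\pm1$ by Lemma \ref{powers}. Replacing $t_0'$ by its inverse if necessary, we assume $\nu=1$. Orient $\Lambda$ using the direction of $t_0$ and the orientation of $M$, and similarly $\Lambda'$. Then $\det f=\deg\Phi=1$ by Proposition \ref{degree}. So the indefinite quadratic forms
\[
P(x)=\det(x,Ax),\qquad P'(y)=\det(y,A'y)
\]
satisfy $P'(f(x))=P(x)$.

\begin{proposition}\label{integral}
After composing $\Phi$ with conjugation by a profinite power of $t'$, we have $f(\Lambda)=\Lambda'$.
\end{proposition}

\begin{proof}
We use Hirzebruch's resolution of a cusp \cite[Section 2]{Hir}. Let $C$ be one of the four open cones in $\Lambda\otimes\R$ bounded by the eigenlines of $A$. The lattice points on the boundary of the convex hull of $C\cap\Lambda$ form a sequence $(u_i)_{i\in\Z}$. Any two consecutive terms are a basis of $\Lambda$, and $u_{i+r}=Au_i$ for some $r\ge1$.

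For $k\ge3$, the mapping torus $Y_k$ of $A^k$ on $(\Lambda\otimes\R)/\Lambda$ bounds, up to orientation, a complex surface $X_k$ which is a regular neighborhood of a cycle of $kr$ spheres. Their self-intersection numbers repeat with period $r$, and $b_2(X_k)=kr$. Translation by a torsion point of the torus fixed by $A^k$ extends from $Y_k$ to $X_k$. If the point is $y_1u_i+y_2u_{i+1}$, then the rotation angles at the $i$th node of the cycle are $2\pi y_1$ and $2\pi y_2$. If the point is not zero, the fixed set consists of nodes and entire spheres of the cycle.

Take $n=n_m$ as in \eqref{lucas} and $k=2m$. Since $A^m-A^{-m}=n(A-A^{-1})$, we have $A^k\equiv I\pmod n$. Note that $k=O(\log n)$. Here and below, constants do not depend on $m$.

The form $P$ has constant sign on $C\cup-C$. Fix $x\in\Lambda$ such that $q=P(x)$ has the opposite sign. The subgroup generated by $n\Lambda$ and $t^k$ is normal in $\pi_0$. The associated cover is $Y_k$, and $x$ acts on it as the translation $g$ by $x/n$. For large $m$ we have $g\ne1$.

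For $0\le i<kr$, choose
\[
x_i=a_iu_i+b_iu_{i+1}\equiv x\pmod{n\Lambda},\qquad |a_i|,|b_i|\le n/2.
\]
Then $P(x_i)\equiv q\pmod n$. Call the $i$th node \emph{exact} if $P(x_i)=q$. Since $P$ is $A$--invariant, its coefficients in the bases $(u_i,u_{i+1})$ are bounded. So at a node which is not exact we have $\max(|a_i|,|b_i|)\ge c\sqrt n$ for a constant $c>0$. The component of the fixed set through such a node contributes $O(n^{3/2})$ to \eqref{gsig} if it is a point, and $O(n)$ if it is a sphere. All these components, together with $\sign(g,X_k)$, contribute
\begin{equation}\label{error}
O(n^{3/2}\log n).
\end{equation}

At an exact node, $x_i$ is non-zero and lies outside $C\cup-C$. Since $u_i,u_{i+1}\in C$, this forces $a_ib_i<0$. So the node is an isolated fixed point, and its contribution
\[
-\cot(\pi a_i/n)\cot(\pi b_i/n)
\]
is non-negative. For large $m$ we have $x_0=x$, and this node contributes at least a positive constant times $n^2$. Hence
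\begin{equation}\label{large}
|\sigma(g,Y_k)|\ge c_1n^2
\end{equation}
for large $m$, with $c_1>0$.

The corresponding cover of $M'$ is the mapping torus of an affine map with linear part $A'^k$. This map has a fixed point, so the cover is $Y_k'$, and $\Phi(g)$ is translation by $f(x)/n$. Make the same construction for it, with $f(x)\bmod n$ in place of $x$. We have $P'(f(x))=q$, so the estimate \eqref{error} applies. If no node were exact, \eqref{match} would contradict \eqref{large}. Thus for every large $m$ there is $y_m\in\Lambda'$ with
\[
P'(y_m)=q,\qquad y_m\equiv f(x)\pmod{n_m}.
\]

The solutions of $P'=q$ in $\Lambda'$ fall into finitely many orbits under $A'$. Every integer divides $n_m$ when $m$ is a large factorial, because the sequence $(n_m)$ is periodic modulo any integer and $n_0=0$. Along a subsequence of factorials we therefore have $y_m=A'^{j_m}y$ for a fixed $y\in\Lambda'$, with $j_m\to j\in\hZ$ and $y_m\to f(x)$. So $f(x)=A'^jy$.

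After conjugating by $t'^{-j}$ we have $f(x)=y$ and $f(Ax)=A'y$. Thus the matrix of $f$ is rational. It lies in $\mathrm{GL}_2(\hZ)$, and hence in $\mathrm{GL}_2(\Z)$.
\end{proof}

\subsection{Proof of Theorem \ref{key} for Sol manifolds}

We now have an orientation-preserving isomorphism $f\co\Lambda\to\Lambda'$ with $fA_0=A_0'f$. If $M$ is a torus bundle, this gives $M\cong M'$.

Suppose that $D$ is dihedral. Write $M=(T^2\times\R)/D$, where the generators $s_1,s_2$ act on $\R$ as the reflections in $0$ and $1$, and $t_0=s_1s_2$. Do the same for $M'$. The isomorphism $\widehat D\to\widehat D'$ sends $s_i$ to $t_0'^{\,j}s_i'$ for $i=1,2$, with one $j\in\hZ$. Then $A_0'^{\,j}=fs_1f^{-1}s_1'$ is an invertible integer matrix commuting with $A_0'$. By the unit theorem, some positive power of it is an integral power of $A'_0$. By Lemma \ref{powers} a positive multiple of $j$ is an integer, and so $j\in\Z$.

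The interval $[-j,1-j]$ is a fundamental domain for $D'$, and $t_0'^{\,j}s_1'$ and $t_0'^{\,j}s_2'$ are the reflections in its ends. Thus $f$ intertwines the involutions of the two twisted $I$--bundles in $M$ with those in $M'$, and it respects the direction of $\R$. By Lemma \ref{klein}, it extends to an orientation-preserving diffeomorphism $M\to M'$.

\section{Non-geometric manifolds}\label{sec-jsj}

\subsection{The JSJ tori}

Let $M$ and $M'$ be non-geometric. A JSJ piece is hyperbolic, or a copy of $K$, or Seifert fibered over a hyperbolic orbifold. We call a piece of the last kind \emph{major}.

The group $\hpi$ acts on the profinite Bass--Serre tree of the JSJ decomposition. The stabilizers are the conjugates of the completed fundamental groups of the pieces and of the tori. By \cite[Theorem B and Section 4]{WZ19}, there is a $\Phi$--equivariant isomorphism between the trees of $M$ and $M'$. It matches pieces of the same kind \cite{WZ17,WZ19}. Restricting the actions, we also get compatible matchings of the lifted decompositions of corresponding finite covers.

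For each JSJ torus $T$, a conjugate of $\Phi$ restricts to an isomorphism
\[
f_T\co\pi_1T\otimes\hZ\to\pi_1T'\otimes\hZ.
\]
It is well defined because edge stabilizers are abelian. For each piece $S$ we get an isomorphism $\Phi_S\co\widehat{\pi_1S}\to\widehat{\pi_1S'}$ which agrees with $f_T$, up to conjugation, on each boundary torus $T$. If $S$ is major with fiber $h$, then $\Phi_S(h)=h'^{\lambda_S}$ for a unit $\lambda_S\in\hZ^\times$, defined up to sign. This unit is the same for every piece lying over $S$ in a finite cover.

Coorient the tori of $M$ and $M'$ in corresponding ways. The action on the tree gives a Mayer--Vietoris homomorphism
\[
H_3(\hpi;\hZ)\to\bigoplus_TH_2(T;\hZ),
\]
which sends $[M]$ to $\sum[T]$ and commutes with $\Phi$. By Proposition \ref{degree},
\begin{equation}\label{det}
\det f_T=1\quad\text{for every }T.
\end{equation}

\begin{lemma}\label{cusped}
If $S$ is a hyperbolic piece, there is a diffeomorphism $S\to S'$ inducing $f_T$ on each boundary torus $T$.
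\end{lemma}

\begin{proof}
By Theorem \ref{xu} and Mostow--Prasad rigidity, $\Phi_S$ is induced up to conjugation by a diffeomorphism. The completed cusp subgroups form a malnormal family in $\widehat{\pi_1S'}$ \cite[Lemma 4.5]{WZ17}. So the diffeomorphism takes $T$ to $T'$, and on $T$ it differs from $f_T$ by conjugation by an element of the abelian group $\widehat{\pi_1T'}$.
\end{proof}

\subsection{The fibers of the major pieces}

\begin{proposition}\label{lambda}
For every major piece $S$ we have $\lambda_S=\pm1$.
\end{proposition}

\begin{proof}
Suppose that $T$ lies between major pieces $S_1$ and $S_2$. Their fibers $h_1,h_2$ are independent in $\pi_1T$. By \eqref{det},
\[
\det(h_1,h_2)=\pm\lambda_{S_1}\lambda_{S_2}\det(h_1',h_2').
\]
So the unit $\lambda_{S_1}\lambda_{S_2}$ is rational, hence equal to $\pm1$. If a major piece $S$ is adjacent to a hyperbolic piece, then $\lambda_S=\pm1$ by Lemma \ref{cusped}. The copies of $K$ are leaves of the JSJ graph, so removing them leaves it connected. This proves the proposition when $M$ has a hyperbolic piece. If $M$ is a graph manifold, it shows that we need only treat one major piece.

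Take the covers $Y_n$ and the pieces $v,w$ of Lemma \ref{covers}. The number $s$ of pieces of $Y_n$ and the units $\lambda_v,\lambda_w$ do not depend on $n$. The corresponding cover $Y_n'$ is plumbed, with the same graph. Indeed, the lifts of copies of $K$ have abelian fundamental groups, so they are collars of tori and may be ignored. Each other piece has a central fiber and a torsion-free base group, so it is a product. Adjacent fibers generate the completed group of the torus between them, so they form a basis.

The intersection matrix for $Y_n$ is divisible by $n$. Hence there is a homomorphism $\pi_1Y_n\to(\Z/n)^2$ sending $h_v$ to $(1,0)$, $h_w$ to $(0,1)$, and all other fibers to $0$. The associated cover extends to a cover $X$ of the plumbing, branched along $\Sigma_v\cup\Sigma_w$. The space $X$ is a smooth manifold: over a point of $\Sigma_v\cap\Sigma_w$ the projection has the local form $(z_1,z_2)\mapsto(z_1^n,z_2^n)$. It deformation retracts to a union of at most $sn^2$ closed surfaces meeting in points, so $b_2(X)\le sn^2$.

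Let $g=(1,1)$. Its fixed points in $X$ are the $n$ points over $\Sigma_v\cap\Sigma_w$. Each contributes $\pm\cot^2(\pi/n)$ to \eqref{gsig}, and the signs are all equal. Therefore
\[
|\sigma(g,\partial X)|\ge n\cot^2\frac\pi n-sn^2.
\]
The corresponding homomorphism for $Y_n'$ sends $h_v'^{\lambda_v}$ to $(1,0)$, $h_w'^{\lambda_w}$ to $(0,1)$, and the other fibers to $0$. In the resulting branched cover $X'$, the element $g$ again has $n$ fixed points, now with angles $\pm2\pi\lambda_v/n$ and $\pm2\pi\lambda_w/n$. Therefore
\[
|\sigma(g,\partial X')|\le n\Bigl|\cot\frac{\pi\lambda_v}n\Bigr|\cot\frac\pi n+sn^2.
\]
By \eqref{match}, for $n\ge3$ we get
\[
\Bigl|\cot\frac{\pi\lambda_v}n\Bigr|\ge\cot\frac\pi n-2sn\tan\frac\pi n.
\]
The last term is bounded, so for large $n$ the right side exceeds $\cot(2\pi/n)$. Thus $\lambda_v\equiv\pm1\pmod n$ for all large $n$, and $\lambda_v=\pm1$.
\end{proof}

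\begin{lemma}\label{tori}
For every JSJ torus $T$ we have $f_T(\pi_1T)=\pi_1T'$.
\end{lemma}

\begin{proof}
If $T$ is adjacent to a hyperbolic piece, use Lemma \ref{cusped}. Otherwise it suffices to find two independent vectors of $\pi_1T$ whose images are integral. If both sides are major, take the two fibers and use Proposition \ref{lambda}. Both sides cannot be copies of $K$, since $M$ is non-geometric. If one side is major with fiber $h$ and the other is $K$, take $h$ and its image under the involution of $\pi_1\partial K$. They are independent, since otherwise the fibration would extend over $K$. Their images are integral because $f_T$ commutes with the involutions.
\end{proof}

\subsection{Proof of Theorem \ref{key} for non-geometric manifolds}

We claim that every piece $S$ has a diffeomorphism to $S'$ inducing $f_T$ on each boundary torus. For hyperbolic pieces this is Lemma \ref{cusped}. For copies of $K$ it follows from Lemmas \ref{tori} and \ref{klein}.

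Let $S$ be major, with fiber $h$. (Xu \cite{Xu24} proves closely related rigidity statements for Seifert pieces with prescribed boundary behavior.) Choose a large integer $m\ge3$, and on each boundary torus $T$ a slope $\gamma_T$ meeting $h$ exactly $m$ times. Let $\bar S$ be the Dehn filling of $S$ along these slopes, and $\bar S'$ the filling of $S'$ along the slopes $f_T(\gamma_T)$. Both are closed Seifert manifolds over hyperbolic orbifolds. Adding $mh$ to one slope if necessary, we may assume that $\bar S$ has non-zero Euler number.

The map $\Phi_S$ descends to an isomorphism $\widehat{\pi_1\bar S}\to\widehat{\pi_1\bar S'}$, to which we apply Lemma \ref{kappa}. As the Euler number is non-zero, $\kappa=\pm1$. The isomorphism matches the cores of the filling tori. These have equal Seifert invariants $(m,b)$, because $f_T$ preserves the orientation, the fiber up to sign, and the filling slope. Hence $\kappa\equiv1\pmod m$, and so $\kappa=1$.

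Thus there is an orientation-preserving, fiber-preserving diffeomorphism $\bar S\to\bar S'$ matching the filling tori. It restricts to a diffeomorphism $S\to S'$. On each boundary torus this preserves the orientation, and it agrees with $f_T$ up to sign on $h$ and on $\gamma_T$. So it induces $\pm f_T$.

If the base is orientable, the fiber is central and the sign is the same on all boundary tori. It can be changed by a diffeomorphism of $\bar S$ which reverses both the base and the fiber and preserves each exceptional fiber. If the base is non-orientable, each sign can be changed separately, by dragging the corresponding cone point around an orientation-reversing loop. This proves the claim.

The two diffeomorphisms induced on a JSJ torus from its two sides agree on $\pi_1$, so they are isotopic. Hence the diffeomorphisms of the pieces glue to a diffeomorphism $M\to M'$. It preserves the orientation by \eqref{det}. This completes the proof of Theorem \ref{key}. \qed

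\begin{remark}
The multiset $R_G(M)$ can be computed from a triangulation of $M$. One lists the homomorphisms $\varphi$, searches for a triangulated manifold $W$ as in Section \ref{intro-rho}, and computes signatures. So whenever two framed links in $S^3$ are not related by Kirby moves, Theorem \ref{main2} provides a finite group for which a signature computation proves it. Our argument gives no bound on the order of this group.
\end{remark}

\end{document}
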